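\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{conv}[equation]{Convention}

\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\Z{\mathbb Z}\def\F{\mathbb F}\def\T{\mathbb T}
\def\O{\mathcal O}\def\EE{\mathcal E}\def\cZ{\mathcal Z}\def\cP{\mathcal P}
\def\m{\mathfrak m}\def\<{\langle}\def\>{\rangle}
\def\GL{{\rm GL}}\def\As{{\rm As}}\def\br{{\rm br}}\def\alg{{\rm alg}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
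\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{c-Ind}

\begin{document}

\title[Integral period relations over CM-fields]{Integral period relations for Asai and Rankin--Selberg $L$-functions over CM-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a conjugate self-dual cohomological automorphic representation of $\GL_n$ over a CM-field of degree $2d$. Grobner and Lin related the critical value $L^S(1,\Pi,\As^{(-1)^n})$, up to an algebraic number, to $(2\pi i)^{dn}$ times the Whittaker period of $\Pi$. We study this algebraic number at a prime $p$, for every $n$, when $\Pi$ descends to a definite unitary group. Under explicit conditions on $p$ it is divisible by the congruence number of the descent. Under Taylor--Wiles hypotheses it equals that number up to a unit, and hence gives the order of the adjoint Selmer group. As an application we bound the denominators of quotients of critical Rankin--Selberg and Asai $L$-values. The main new ingredient is a non-vanishing theorem modulo $p$ for Gan--Gross--Prasad periods.
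\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{From rationality to integrality}
Deligne's conjecture describes a critical $L$-value as an algebraic multiple of a period. The conjecture of Bloch and Kato names the multiple: once the period is normalized integrally, it should essentially be the order of a Selmer group. This paper takes the second step for the $L$-values studied by Grobner and Lin.

Let $F$ be a CM-field with maximal totally real subfield $F^+$ of degree $d$. Let $\Pi$ be a cohomological isobaric sum of distinct conjugate self-dual cuspidal representations, of total rank $n$. Building on \cite{GHLa}, Grobner and Lin prove in \cite[Thm.\ B]{GL}, under a regularity or non-vanishing hypothesis, that
\[
L^S(1,\Pi,\As^{(-1)^n})\ \sim\ (2\pi i)^{dn}\,p(\Pi).\tag{$*$}
\]
Here $p(\Pi)$ is the bottom-degree Whittaker period, and ``$\sim$'' hides an unspecified algebraic number. Their Thm.\ A is a similar relation for $\GL_n\times\GL_{n-1}$, and their Thm.\ C is the quotient of the two. Since then, Li--Liu--Sun \cite{LLS} have proved the Rankin--Selberg relation without auxiliary hypotheses, and Hara--Miyazaki--Namikawa \cite{HMN} have proved integrality of its algebraic part. For rationality results in other ranks see \cite{GHLi}.

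To determine the algebraic number in $(*)$ is to prove an {\it integral period relation} for base change. Tilouine and Urban \cite{TU} obtained such a relation for the quadratic base change of an elliptic modular form. One divisibility comes from a modular symbol, following Hida \cite{Hi}. The opposite one rests on the theorem of Cornut and Vatsal on non-vanishing modulo $p$. In higher rank the first method has been used by Ricoul \cite{Ri} for $\GL_3$ over real quadratic fields; he also reports on work of Balasubramanyam and Tilouine in the CM-case. As explained in \cite{Ri}, the obstacle to the opposite divisibility is the lack of a substitute for Cornut--Vatsal. We provide a substitute for definite unitary groups of every rank.

\subsection*{Main results I: Two divisibilities for Asai $L$-values}
Let $U_n/F^+$ be the unitary group of a totally positive diagonal Hermitian form. Let $\pi$ be an automorphic representation of $U_n$ of weight $\lambda$, whose base change $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$ is an isobaric sum of conjugate self-dual cuspidal representations. Let $S$ be a finite set of finite places of $F^+$, outside which $F/F^+$ and $\pi$ are unramified and the form is unimodular. Let $S_0\subseteq S$ consist of the non-split places. We assume that $\pi_v$ is generic for $v\in S_0$, that is, it has a Whittaker functional with respect to a minimal parabolic subgroup. {\it Every} conjugate self-dual cohomological cuspidal $\Pi$ arises in this way, unless $d$ is odd and $n\equiv2\bmod4$.

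Fix an isomorphism $\C\cong\bar\Q_p$ and let $\O$ be the valuation ring. We write $x\mid y$ if $y\in x\O$, and $x\doteq y$ if $y\in x\O^\times$. Let $\rho$ be the Galois representation of $\Pi$ and $\bar\rho$ its semisimplified reduction. Let $\omega$ be the cyclotomic character modulo $p$, and $|\lambda|$ the largest absolute value of a coordinate of $\lambda$. Our hypotheses are:
\begin{enumerate}
\item[(H1)] $p>2(n+|\lambda|+2)$, $p$ is unramified in $F$ and prime to $S$, and $p\nmid q_v+1$ for $v\in S_0$.
\item[(H2)] For some $g\in G_F$, $\omega(g)$ is not a quotient of two (possibly equal) eigenvalues of $\bar\rho(g)$.
\end{enumerate}
The second one holds, for instance, if $\zeta_p$ is not in the field cut out by $\ad\bar\rho$.

Let $\Omega(\Pi)$ be the integrally normalized Whittaker period (Def.\ \ref{def:period}). Let $L^\natural$ be $L^S$ completed by the naive Euler factors \eqref{eq:naive} at the split places of $S$. Put
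\[
L^{\alg}(\Pi):=\frac{L^\natural(1,\Pi,\As^{(-1)^n})}{(2\pi i)^{dn}\,\Omega(\Pi)}.
\]
There are two usual congruence numbers (Def.\ \ref{def:eta}). The number $\eta(\pi)$ is the greatest common divisor of the Petersson products of integral forms in $\pi$ and $\pi^\vee$. The number $\eta^\sharp(\Pi)$ measures congruences of Hecke eigenvalues with other conjugate self-dual representations.

\begin{thmA}
Assume {\rm(H1)} and {\rm(H2)}. Then $L^{\alg}(\Pi)$ is integral, and
\[
\eta(\pi)\ \big|\ L^{\alg}(\Pi).
\]
If $\bar\rho$ is irreducible, then also $L^{\alg}(\Pi)\mid\eta^\sharp(\Pi)$.
\end{thmA}

The first divisibility is the main result. It requires neither that $\Pi$ be cuspidal nor that $\bar\rho$ be irreducible. The second follows the method of \cite{Hi,TU}, and our contribution to it is the determination of the local constants.

\subsection*{Main results II: The exact value}
If $\bar\rho$ is irreducible, then $\ad\rho$ extends to $G_{F^+}$, with $L$-function $L(s,\Pi,\As^{(-1)^n})$. Let ${\rm Sel}(\ad\rho)\subseteq H^1(F^+,\ad\rho\otimes\Q_p/\Z_p)$, formed over a finite coefficient ring, consist of the classes that are unramified outside $S$ and $p$ and Fontaine--Laffaille at $p$.

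\begin{thmB}
Assume {\rm(H1)} and {\rm(H2)}. Suppose that $n\geq2$, that $S$ contains the places dividing the discriminant of $F$, that $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible, and that $H^0(F_v^+,\ad\bar\rho(1))=0$ for $v\in S$. Then
\[
L^S(1,\Pi,\As^{(-1)^n})\ \doteq\ (2\pi i)^{dn}\,\Omega(\Pi)\,\eta(\pi),
\]
and $\eta(\pi)$ generates the Fitting ideal of the finite module ${\rm Sel}(\ad\rho)$.
\end{thmB}

This is the $p$-part of the Bloch--Kato formula for the adjoint motive of $\pi$, with the Whittaker period in place of the motivic one.

\subsection*{Main application: Rankin--Selberg $L$-functions}
We deduce an integral form of \cite[Thm.\ A and Thm.\ C]{GL}.

\begin{thmC}
Let $\Pi$ and $\Pi'$, of ranks $n$ and $n+1$, satisfy the assumptions of Thm.\ B with the same $S$, and let their weights interlace. For every critical point $\frac12+m$ the number
\[
L^{\alg}_m:=\frac{L^S(\frac12+m,\Pi\times\Pi')}{(2\pi i)^{mdn(n+1)-dn(n-1)/2}\,\Omega(\Pi)\Omega(\Pi')}
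\]
is integral, and
\[
\frac{L^S(\frac12+m,\Pi\times\Pi')}{L^S(1,\Pi,\As^{(-1)^n})\,L^S(1,\Pi',\As^{(-1)^{n+1}})}\ \doteq\ (2\pi i)^{mdn(n+1)-d(n+1)(n+2)/2}\,\frac{L^{\alg}_m}{\eta(\pi)\eta(\pi')}.
\]
\end{thmC}

The integrality of $L^{\alg}_m$ is a variant of the theorem of \cite{HMN}. The second formula bounds the denominators in \cite[Thm.\ C]{GL}, at all critical points at once, by two adjoint Selmer groups.

Our results do not cover representations without a definite descent, nor the primes excluded by (H1) and (H2). Without the hypotheses of Thm.\ B we prove only the divisibilities of Thm.\ A. Like \cite{GL}, we use the endoscopic classification for unitary groups \cite{KMSW}.

\subsection*{About the proofs}
The cycle defined by $\GL_{n+1}/F^+$ gives integral bottom-degree classes for $\GL_{n+1}/F$. We pair them with an integral class of $\Pi$. By the Ichino--Ikeda formula, the result is $L^{\alg}(\Pi)/\eta(\pi)$ times a sum of squares of unitary periods, up to local constants. We find the archimedean constant by counting intersection points. The interpretation of archimedean Jacquet--Rallis orbital integrals as intersection numbers is due to Mihatsch--Sankaran--Yang \cite{MSY}.

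It remains to make the sum of squares a unit. The period is easily made non-zero modulo $p$, but it lies in a non-reduced Hecke algebra, where its square may vanish. We add Taylor--Wiles primes on $U_{n+1}$ until that algebra is close enough to a power series ring. A related use of auxiliary primes, for twists by characters, appears in \cite{KN}. The Galois-theoretic conditions on $U_{n+1}$ are forced by supercuspidal types. At non-split places these are microlocal test vectors in the spirit of \cite{NV}.

\section{Preliminaries}

\subsection{Groups, weights and measures}
Put $N=n+1$, $G_n=R_{F/F^+}\GL_n$ and $G_n^+=\GL_n/F^+$. Adeles are those of $F^+$, and $\varepsilon$ is the quadratic character of $F/F^+$. We let $U_N$ be the group of the form obtained by adding a basis vector $e$ of length one, with dual covector $e^*$. The letter $v$ denotes a finite place of $F^+$, with uniformizer $\varpi$, residue characteristic $\ell$ and residue cardinality $q$, and $w$ is a place of $F$ above it. If $v$ splits, we identify $U_n(F^+_v)$ with $\GL_n(F_w)$. In rank $n$ we write $\As$ for $\As^{(-1)^n}$. The phrase ``modulo $p$'' refers to the maximal ideal of $\O$, with residue field $\F$. A vector is {\it primitive} if it is integral and non-zero modulo $p$.

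Fix a CM-type. A weight $\lambda$ is a family of dominant weights of $\GL_n$ indexed by it. It defines a representation $V_\lambda$ of $\GL_n(F)$. All weights in rank $n$ will be {\it small}, meaning that $2|\lambda|+n<p$. Then $V_\lambda$ has an essentially unique lattice $L_\lambda$, its reduction is irreducible, and $\dim V_\lambda\doteq1$.

Weights $\lambda,\lambda'$ of ranks $n,N$ {\it interlace} if there is a non-zero $\GL_n(F)$-invariant form $\br$ on $V_\lambda\otimes V_{\lambda'}$. We take $\br$ and the corresponding form $\br^\vee$ on the duals to be primitive. By the linkage principle \cite[II.6]{Ja}, the restriction of $L_{\lambda'}$ to $\GL_n$ is a direct sum of lattices with irreducible reduction. Hence $\br:L_{\lambda'}\to L_\lambda^\vee$ is onto and $\br(\br^\vee)\doteq1$.

We use an auxiliary finite set $T$ of finite places prime to $p$, outside which all data are unramified. At $v\in T$, Haar measures are given by invariant gauge forms, so that {\it open pro-$\ell$ subgroups have volume $\doteq1$}. Outside $T$, the integral points have volume one. Partial $L$-functions always omit the archimedean places.

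\subsection{Definite unitary groups}\label{sect:unitary}
A form of weight $\lambda$ is a smooth function $\varphi:U_n(\A_f)\to V_\lambda$ with $\varphi(\gamma g)=\gamma\varphi(g)$ for $\gamma\in U_n(F^+)$. It is {\it integral} if it is unramified at $p$ and $\varphi(g)\in g_pL_\lambda$ for all $g$. Integration over $U_n(F^+)\backslash U_n(\A_f)$ defines the pairing $\<\varphi,\varphi^\vee\>$ between dual weights, and the period
\[
\cP(\varphi,\varphi')=\int\br(\varphi(h),\varphi'(h))\,dh
\]
for $\varphi'$ of weight $\lambda'$ on $U_N$.

We use the following facts from \cite[Thms.\ 1.6.1, 1.7.1]{KMSW}. A representation $\pi$ whose base change $\Pi$ is a sum of cuspidal representations has multiplicity one. If $\Pi$ is conjugate self-dual, cohomological and cuspidal, every member of its global packet is automorphic. At split places $\Pi_w=\pi_v$ and $\Pi_{\bar w}=\pi_v^\vee$. Moreover, $\Pi$ and $\pi$ are tempered, and the Galois representation satisfies local-global compatibility at all places, see \cite[\S2.3]{LTXZZ}. Geometric Frobenius has eigenvalues $q_w^{(n-1)/2}$ times the Satake parameters.

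The automorphism $g\mapsto\bar g$ takes $L_\lambda$ to $L_\lambda^\vee$, and local irreducible representations to their duals \cite[Ch.\ 4]{MVW}. Thus $\varphi^*(g):=\varphi(\bar g)$ defines a map $\pi\to\pi^\vee$ which preserves integrality. We may arrange that $\cP(\varphi^*,\varphi'^*)=\cP(\varphi,\varphi')$. At split places, $\bar g$ is ${}^tg^{-1}$ up to a fixed diagonal conjugation.

Let $K_1(c)\subseteq\GL_n(\O_w)$ consist of the matrices with last row $\equiv(0,\dots,0,1)$ modulo $\varpi^c$. Let $K=\prod_{v\notin S_0}K_v$, where $K_v=K_1(c_v)$ at a split place with $\pi_v$ of conductor $c_v$, and $K_v=U_n(\O_v)$ otherwise.

\begin{defn}\label{def:eta}
We let $\eta(\pi)$ generate the ideal spanned by the numbers $\vol(K)^{-1}\<\varphi,\varphi^\vee\>$, for integral $K$-invariant $\varphi\in\pi$ and $\varphi^\vee\in\pi^\vee$.

For cuspidal $\Pi$, consider the other conjugate self-dual cuspidal representations with the same weight and the same $\bar\rho$ that are unramified outside $S$. We let $\eta^\sharp(\Pi)$ generate the ideal of eigenvalues on $\Pi$ of those integral Hecke operators, at split places prime to $S$ and $p$, which kill all of them.
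\end{defn}

Let $\Pi$ and $\Pi'$ have $k$ and $k'$ cuspidal summands. The Ichino--Ikeda formula, proved in \cite{BLZZ} and \cite{BCZ}, reads
\begin{equation}\label{eq:II}
\cP(\varphi,\varphi')\cP(\varphi^\vee,\varphi'^\vee)=\frac{2^{-k-k'}c_{\lambda,\lambda'}\,L^T(\frac12,\Pi\times\Pi')}{L^T(1,\Pi,\As)L^T(1,\Pi',\As)}\int_{U_n(F^+_T)}\<h\varphi,\varphi^\vee\>\<h\varphi',\varphi'^\vee\>\,dh,
\end{equation}
with a constant $c_{\lambda,\lambda'}\doteq(2\pi)^{dN(N+1)/2}$ independent of $\pi$ and $\pi'$. To find it, apply the formula with Tamagawa measures to the archimedean vectors $\br$ and $\br^\vee$. By Schur orthogonality, $c_{\lambda,\lambda'}$ is the product of the unit $\br(\br^\vee)/(\dim V_\lambda\dim V_{\lambda'})$, of $\prod_{j\leq N}L^T(j,\varepsilon^j)$, and of the ratio of the Tamagawa measure of $U_N$ to ours (with archimedean volume one). Up to discriminants, the last two factors multiply to $\prod_{j\leq N}((2\pi)^j/(j-1)!)^d$.

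\subsection{Whittaker periods and the Rankin--Selberg pairing}
Let $X_n$ be the space of $d$-tuples of positive definite Hermitian forms on $\C^n$. Put
\[
\tilde Y_n=G_n(F^+)\backslash X_n\times G_n(\A_f),\qquad Y_n=\tilde Y_n/\R_{>0},\qquad b_n=dn(n-1)/2.
\]
The coefficient system is $\EE_\lambda=\End(V_\lambda)$, with action $x\mapsto gx\bar g^{-1}$ and lattice $\End(L_\lambda)$. A class is {\it integral} at a given level, always maximal at $p$, if it comes from the cohomology with coefficients in this lattice. By (H1), all stabilizers have order prime to $p$.

We take Whittaker models with respect to $\psi^{(-1)^n}$, where $\psi$ is a character of $\A_F/F$ which is trivial on $\A$ and unramified at $p$. At places unramified in $F$ we make it unramified by a diagonal conjugation over $F_v^+$. This changes the formulas below only by fixed powers of primes $\ell\neq p$. We write $W^\circ$ for products of newvectors with value $1$ at the identity.

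The representation $\Pi_\infty$ depends only on $\lambda$. A generator of its one-dimensional cohomology in degree $b_n$ defines an embedding
\[
\Upsilon:W(\Pi_f)\hookrightarrow H^{b_n}(Y_n,\EE_\lambda),
\]
see \cite[\S1.5]{GL}. The generator will be fixed in Conv.\ \ref{conv}.

\begin{defn}\label{def:period}
Consider the vectors $W=W_{S_0}\otimes W^\circ$ for which $\Upsilon(W)$ is integral at some level that agrees outside $S_0$ with the level of the newvector. We let $\Omega(\Pi)^{-1}$ generate the $\O$-module of their values $W(1)$.
\end{defn}

This module is bounded, as \S\ref{sect:lower} shows. It is principal, because the lattice and the Whittaker functional are defined, up to a scalar, over a discretely valued field. If $S_0$ is empty, the definition says that $\Upsilon(W^\circ)/\Omega(\Pi)$ is primitive.

For interlacing weights put $B(x\otimes x')=\br((x\otimes x')\br^\vee)$, an integral invariant form on $\EE_\lambda\otimes\EE_{\lambda'}$. The map $\tilde Y_n\to Y_N$ is proper and $\dim\tilde Y_n=b_n+b_N$. So we have a pairing
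\[
\<y,y'\>=\int_{\tilde Y_n}B(y\wedge y'),\qquad y\in H^{b_n}(Y_n,\EE_\lambda),\quad y'\in H_c^{b_N}(Y_N,\EE_{\lambda'}).
\]
It may be computed with forms of moderate growth and of rapid decay \cite{Bo}. If $y$ and $y'$ are integral at levels containing a compact open subgroup $C\subset G_n(\A_f)$, then
\begin{equation}\label{eq:int}
\<y,y'\>\in\vol(C)\,\O.
\end{equation}
For cuspidal $\Pi'$, Rankin--Selberg unfolding gives
\begin{equation}\label{eq:RS}
\<\Upsilon(W),\Upsilon(W')\>=z_{\lambda,\lambda'}\,L^T(\tfrac12,\Pi\times\Pi')\,Z_T(W,W').
\end{equation}
Here $Z_T$ is the product of the local zeta integrals at $s=\frac12$, and $z_{\lambda,\lambda'}$ is an archimedean constant.

\begin{lem}\label{lem:kir}
Let $w\nmid p$, $W\in W(\Pi_w)$ and $W'\in W(\Pi'_w)$. There is $D\in\O[\GL_N(F_w)]$ such that the zeta integral of $(W,DW')$ is constant in $s$ and $\doteq W(1)W'(1)$.
\end{lem}
\begin{proof}
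By averaging over the unipotent matrices of column $j+1$, we may multiply $W'|_{\GL_j}$ by any $\O$-valued Schwartz function of the last row. This is an integral operation, since $\ell\neq p$. For $j=1,\dots,n$ in turn, use the characteristic function of a sufficiently small neighbourhood of $(0,\dots,0,1)$. The resulting function on $\GL_n$ is supported, modulo the unipotent subgroup, on an open pro-$\ell$ subgroup fixing $W$, and equals $W'(1)$ there.
\end{proof}

\section{Auxiliary supercuspidal representations}

\subsection{Split places}
Let $v\nmid p$ be split and let $I^+\subset\GL_N(F_w)$ be the pro-$\ell$ Iwahori subgroup. For a non-trivial character $\psi_0$ of the residue field put
\[
\chi(g)=\psi_0(g_{12}+\dots+g_{N-1,N}+\varpi^{-1}g_{N1}),\qquad g\in I^+.
\]
The irreducible representations containing $\chi$ are simple supercuspidal, and contain it once \cite[\S9]{GR}. If $\ell\nmid N$, their parameters are induced from a character of level one of a totally ramified extension of degree $N$ \cite{AL}.

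\begin{lem}\label{lem:ssc}
\begin{enumerate}
\item The $\chi$-parts of the integral cohomology of $Y_N$ with and without compact supports agree. Rationally they are cuspidal. A $\chi$-eigenform of uniform moderate growth is rapidly decreasing.
\item Let $\ell>N^2$ and let $\bar r$ be a reduction of such a parameter. Then $\End(\bar r)$ is spanned by the eigenprojectors, for eigenvalues $\neq1$, of those elements of inertia that have $N$ distinct eigenvalues. In particular $\bar r$ is irreducible on inertia.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By supercuspidality, $\chi$ is non-trivial on the intersection of $I^+$ with the unipotent radical of any proper parabolic subgroup. So $\chi$-eigenforms have no constant terms, and $\chi$ does not occur in Eisenstein cohomology. For a face of the Borel--Serre boundary, the unipotent radical of its fundamental group acts unipotently on the lattice modulo $p$, and non-trivially through $\chi$. Its cohomology with the twisted coefficients therefore vanishes. Hence so does the $\chi$-part of the boundary cohomology.

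(2) Wild inertia acts by characters $\theta_0,\dots,\theta_{N-1}$, and a tame generator $s$ permutes their eigenlines cyclically. Written additively, the characters lie in a line over $\bar\F_\ell$, and $\theta_i=\zeta^i\theta_0$ with $\zeta$ of order $N$. As $\ell>N^2$, some wild element has distinct eigenvalues, all $\neq1$. So the span contains the diagonal matrices, and hence all eigenprojectors of all elements with distinct eigenvalues. It thus contains $(ts)^j$ for all wild $t$. For $0<j<N$ the $N$ characters $\theta_i+\dots+\theta_{i+j-1}$ are distinct. So the $(ts)^j$ span all diagonal multiples of $s^j$.
\end{proof}

\subsection{Non-split places}
Let $v\in S_0$, $G=U_N(F_v^+)$ and $H=U_n(F_v^+)$. As in \cite{CHT}, conjugate self-dual Galois representations are regarded as homomorphisms from $G_{F^+}$ to the group $\mathcal G_N$.

\begin{prop}\label{prop:type}
There are an open pro-$\ell$ subgroup $J^1\subset G$ and a character $\chi$ of $J^1$ with the following properties.
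\begin{enumerate}
\item $\pi_v$ contains the character $\chi^{-1}$ of $J^1\cap H$.
\item Over $\O$, $\ind_{J^1}^G\chi$ is a finite direct sum of lattices $\sigma_\O=\ind_J^G\tau_\O$ in irreducible supercuspidal representations $\sigma$. Here $J$ is compact open, of pro-order prime to $p$.
\item The parameter of each $\sigma$ is a sum of $N$ distinct conjugate self-dual characters. For any reduction $\bar r$ of the associated Galois representation, $H^i(F_v^+,\ad\bar r)=0$ for all $i$.
\end{enumerate}
\end{prop}
\begin{proof}
Identify the Lie algebras with their duals by the trace form and an additive character $\psi^+$ of $F_v^+$. The Whittaker functional of $\pi_v$ belongs to a nilpotent element $-X\in{\rm Lie}(H)$. It is either regular, or, if $H$ is not quasi-split, regular on a non-degenerate hyperplane and zero on the complement. By \cite[\S I]{MW} and \cite{Va}, for a suitable lattice $\Lambda_H$ and all large $m$, the representation $\pi_v$ contains the character $\exp Y\mapsto\psi^+(-\varpi^{-4m}\tr XY)$ of $\exp(\varpi^{2m}\Lambda_H)$.

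We claim that $X$ is the upper left block of a regular semisimple $\Xi\in{\rm Lie}(G)$ with centralizer $U(1)^N$. Multiply by an imaginary scalar, so that all operators are Hermitian. If $X$ is regular, its extension with last column $(u,t)$ has characteristic polynomial
\[
x^{n+1}-tx^n-\sum_{j=0}^{n-1}\<X^ju,u\>\,x^{n-1-j}.
\]
Write $u=h(X)u_0$ with $u_0$ cyclic. The products $h\bar h$ exhaust the units of $F_v^+[x]/(x^n)$ whose constant term is a norm. So we obtain every monic polynomial with constant term in a certain coset of the norms. Choose one with distinct non-zero roots in $F_v^+$. If $X$ is not regular, apply this construction to the hyperplane. This proves the claim.

Let $\Lambda^*$ be the sum of the standard lattice in ${\rm Lie}(U(1)^N)$ and a lattice in its orthogonal complement, and let $\Lambda$ be its dual. For large $m$ put
\[
J^1=\exp(\varpi^{3m}\Lambda),\qquad\chi(\exp Y)=\psi^+(\varpi^{-4m}\tr\Xi Y).
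\]
Then (1) holds. An element $g$ intertwines $\chi$ only if $\Xi+\varpi^m\Lambda^*$ meets its $g$-conjugate. For large $m$ this confines $g$ to any prescribed compact open subgroup $J\supset U(1)^N$. Since $p\nmid2q(q+1)$, we may take $J$ of pro-order prime to $p$. Decompose ${\rm Ind}_{J^1}^J\chi$ into irreducibles $\tau_\O$. They are intertwined only by $J$, which gives (2).

The stable class of $\Xi$ consists of $2^{N-1}$ conjugacy classes, distinguished by the discriminants of the eigenlines. Each class $\Xi'$ gives a character $\chi'$ in the same way. For large $m$ no two of these characters intertwine, so no irreducible representation contains two of them. The characteristic polynomial maps the Haar measures of the sets $\Xi'+\varpi^m\Lambda'^*$ to proportional measures. In other words, the characteristic functions of these sets have proportional stable orbital integrals. By \cite[Cor.\ 1.6]{Wa}, the same holds for their Fourier transforms, and hence for the idempotents of the $\chi'$.

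The sum of the characters in the $L$-packet of $\sigma$ is stable, and it is positive on the idempotent of $\chi$. So every $\chi'$ occurs in the packet, which thus has at least $2^{N-1}$ members. A discrete parameter with $j$ irreducible summands has a packet of $2^{j-1}$ members. Hence the parameter is a sum of $N$ distinct characters $\theta_i$.

The constituents of $\ad\bar r$ are those of $\varepsilon$ and of the ${\rm Ind}(\theta_i/\theta_j)$, $i\neq j$. The character $\theta_i/\theta_j$ of $F_v^\times/F_v^{+\times}$ is non-trivial and of order prime to $p$. If it is unramified, then it is quadratic and $v$ ramifies in $F$. Since $q\not\equiv-1\bmod p$, neither $\ad\bar r$ nor $\ad\bar r(1)$ has a trivial constituent. Local duality and the Euler characteristic formula finish the proof.
\end{proof}

As $\tau$ occurs once in $\sigma$, every admissible lattice in $\sigma$ is a multiple of $\sigma_\O$. Indeed, a lattice with $\tau$-part $\tau_\O$ contains $\sigma_\O$, and it consists of $\tau_\O$-valued functions. In particular, $g\mapsto\bar g$ carries $\sigma_\O$ to $\sigma_\O^\vee:=\ind_J^G\tau_\O^\vee$.

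\section{The Flicker--Rallis classes}

\subsection{Definition}
Let $X_n^+\subset X_n$ consist of the real forms. It has codimension $b_n$, and $G^+_{n,\infty}$ acts on its co-orientation by $\varepsilon_\infty^{n-1}\circ\det$. Choose a Thom form $\Psi_n$ for $X_n^+$, pulled back from $X_n/\R_{>0}$, which is supported in a tube and transforms by this character.

Let $\xi$ be a smooth function on $G_n(\A_f)$ which transforms on the right by $\varepsilon^{n-1}\circ\det$ under $G_n^+(\A_f)$, and has compact support modulo this group. Outside $T$ we take the standard function, supported on $G_n(\O_v)G_n^+(F_v^+)$ and equal to $1$ on $G_n(\O_v)$. The series
\[
\Phi_\xi(g)=\sum_{\gamma\in G_n(F^+)/G_n^+(F^+)}\xi(g^{-1}\gamma)\ \gamma_*\Psi_n\otimes\gamma\bar\gamma^{-1}
\]
is a closed $\EE_\lambda$-valued form of uniform moderate growth. Its class $\cZ(\xi)\in H^{b_n}(Y_n,\EE_\lambda)$ is Poincar\'e dual to a locally finite cycle. So {\it if $\xi$ is $\O$-valued, $\cZ(\xi)$ is integral at every level which fixes $\xi$.}

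\subsection{Spectral components}
Let $\Pi_v$ be a local component of a conjugate self-dual $\Pi$ as above. Let $(W,W^\vee)$ be the invariant pairing of Whittaker functions given by integration over the mirabolic subgroup of $G_n$ modulo the maximal unipotent subgroup. Let $\beta(W^\vee)$ be the corresponding integral over the mirabolic subgroup of $G_n^+$ against $\varepsilon^{n-1}\circ\det$. Define $W_{\xi_v}\in W(\Pi_v)$ by
\[
(W_{\xi_v},W^\vee)=\int_{G_n(F^+_v)/G_n^+(F_v^+)}\xi_v(g)\,\beta(g^{-1}W^\vee)\,dg\qquad\text{for all }W^\vee.
\]
Put $W_\xi=\bigotimes_{v\in T}W_{\xi_v}\otimes W^\circ$.

\begin{prop}\label{prop:spec}
Let $\Pi$ be cuspidal and cohomological for $\EE_\lambda$. The $\Pi$-component of $\cZ(\xi)$ vanishes unless $\Pi$ is conjugate self-dual and unramified outside $T$. In that case it equals
\[
\cZ_\Pi(\xi)=a_\lambda\,\frac{\Upsilon(W_\xi)}{L^T(1,\Pi,\As)},
\]
with a constant $a_\lambda$ independent of $\Pi$ and $\xi$.
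\end{prop}
\begin{proof}
The component is determined by its Poincar\'e pairings with the classes of $\Pi^\vee$ in complementary degree. Unfolding $\Phi_\xi$ turns such a pairing into a Flicker--Rallis period with a fixed archimedean vector. By Flicker's formula \cite[Prop.\ 3.2]{Zh}, it vanishes unless $\Pi$ is conjugate self-dual, and it is then a constant times
\[
{\rm Res}_{s=1}L^T(s,\Pi,\As^{(-1)^{n-1}})\prod_{v\in T}(W_{\xi_v},W_v^\vee).
\]
By the formula of Jacquet--Shalika \cite[Prop.\ 3.1]{Zh}, the pairing of the same class with $\Upsilon(W)$ is a non-zero constant times ${\rm Res}_{s=1}L^T(s,\Pi\times\Pi^\vee)\prod_{v\in T}(W_v,W_v^\vee)$. Now $L^T(s,\Pi\times\Pi^\vee)$ is the product of the two Asai $L$-functions.
\end{proof}

With our measures the standard function gives $W_{\xi_v}\doteq W^\circ/L(1,\Pi_v,\As)$. So $a_\lambda$, like $c_{\lambda,\lambda'}$ and $z_{\lambda,\lambda'}$, does not depend on $T$ up to a unit.

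At a split place, $g\mapsto(g\bar g^{-1})_w$ identifies $G_n/G_n^+$ with $\GL_n(F_w)=U_n(F_v^+)$. The mirabolic pairing identifies $W(\Pi_w)\otimes W(\Pi_{\bar w})$ with the smooth operators of finite rank on $\pi_v$. Then $\beta$ is the trace and $W_f=\pi_v(f)$. By \cite[Prop.\ 4.10]{Zh}, for such operators $A$ and $A'$ one has
\begin{equation}\label{eq:split}
Z_v(A,A')=\int_{U_n(F_v^+)}\tr(\pi_v(h)A)\,\tr(\pi'_v(h)A')\,dh.
\end{equation}
(The constant, which depends only on the measures, is $1$ by the unramified case.) Write $L(s,\Pi_w)=\prod_i(1-\alpha_{w,i}q^{-s})^{-1}$, and define the naive Euler factor
\begin{equation}\label{eq:naive}
L_v^\natural(1,\Pi,\As):=\prod_{i,j}(1-\alpha_{w,i}\alpha_{\bar w,j}q^{-1})^{-1}.
\end{equation}

\begin{lem}\label{lem:local}
Let $v\nmid p$.
\begin{enumerate}
\item If $v$ splits, then $W_{\mathbf 1_{K_v}}\doteq W^\circ/L_v^\natural(1,\Pi,\As)$.
\item If $v$ does not split, there is an $\O$-valued $\xi_v$ with $W_{\xi_v}(1)\mid1$.
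\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\pi_v(\mathbf 1_{K_v})=\vol(K_v)\,W^\circ_w\otimes W^\circ_{\bar w}/(W_w^\circ,W^\circ_{\bar w})$. Newvectors are given on the torus by Schur polynomials \cite{Mi}. So Cauchy's identity gives $(W_w^\circ,W^\circ_{\bar w})\doteq\vol(K_v)L^\natural_v(1,\Pi,\As)$.

(2) Choose $W^\vee$ whose Kirillov function is supported, modulo the unipotent subgroup, on a small principal congruence subgroup, and equals $1$ there. Then $\beta(W^\vee)\doteq1$. Let $\xi_v$ be supported on $CG_n^+(F_v^+)$ and equal to $1$ on $C$, where $C$ is a small congruence subgroup fixing $W^\vee$. Then $(W_{\xi_v},W^\vee)\doteq1$. This is an $\O$-linear combination of values of $W_{\xi_v}$, so one of these values divides $1$. Translate $\xi_v$ accordingly.
\end{proof}

\section{Integral determination of the archimedean factors}

Call $x\in\GL_N$ {\it regular} if $\det(e^*x^{i+j}e)_{0\leq i,j\leq n}\neq0$. The group $\GL_n$ acts freely and properly by conjugation on regular elements. Their orbits are separated by the characteristic polynomial and the numbers $e^*x^ie$. Identify $G_j/G_j^+$ with $\{s:s\bar s=1\}$. The regular orbits of $G_n$ on $G_n/G_n^+\times G_N/G_N^+$, and those of $U_n\times U_n$ on $U_n\times U_N$, are then labelled by the invariants of $x^{-1}x'$, where $(x,x')$ is a point of the orbit.

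We need the following theorem of Beuzart-Plessis \cite[\S5]{BP}. Let $v$ be non-split. Suppose that test functions $\xi_v$ and $f_v$ on these two spaces have the same regular orbital integrals up to the transfer factor, which is a root of unity, and that those of $\xi_v$ vanish on the remaining regular orbits. Then for tempered base changes $\Pi_v\otimes\Pi_v'$,
\begin{equation}\label{eq:BP}
Z_v(W_{\xi_v})=\kappa_v\sum_{\pi_v\otimes\pi_v'}\int_{U_n(F^+_v)}\tr\big((\pi_v\otimes\pi_v')(h)\,(\pi_v\otimes\pi'_v)(f_v)\big)\,dh.
\end{equation}
The sum is over the packet, and $\kappa_v$ is a fixed root of unity times a rational power of $\ell$.

\begin{prop}\label{prop:arch}
For small interlacing weights, $a_\lambda a_{\lambda'}z_{\lambda,\lambda'}\doteq c_{\lambda,\lambda'}$.
\end{prop}
\begin{proof}
We evaluate a simple Jacquet--Rallis trace formula on a single orbit.

{\it Step 1: Test functions.} Choose split places $v_1,v_2\nmid p$. At $v_1$ take $\chi^{-1}\mathbf 1_{I^+}$ in rank $N$, and the characteristic function of a small congruence subgroup in rank $n$. At $v_2$ exchange the roles of the two ranks (with $\chi=1$ if $n=1$). In both cases the orbital integrals are the $\GL_n$-orbital integrals of a multiple of a non-zero idempotent on $\GL_N(F_w)$. This idempotent pairs non-trivially with some irreducible character, which is a locally integrable class function. So its orbital integrals are non-zero on a non-empty open set.

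By weak approximation, choose a regular $\gamma\in U_N(F^+)$ in these two open sets, with $B(1\otimes\gamma)\neq0$, which is integral at $p$ with regular reduction. (A cyclic permutation of an orthonormal basis containing $e$ has regular reduction.) The antilinear involution $\gamma^ie\mapsto\gamma^{-i}e$ preserves $e^\perp$. A basis of $e^\perp$ fixed by it yields a $\GL_n(F)$-conjugate $s$ of $\gamma$ with $s\bar s=1$.

Enlarge $T$ so that it contains a third split place, and so that $\gamma$ is integral with regular reduction outside $T$. Outside $T$, the orbital integrals at $(1,\gamma)$ and $(1,s)$ are $\pm1$, since only the lattice spanned by the $\gamma^ie$, resp.\ the $s^ie$, contributes. At the remaining places of $T$, let $f_v$ be the characteristic function of a small neighbourhood of $(1,\gamma)$. Put $\xi_v=f_v$ at all split places. At the non-split places let $\xi_v$ be a matching function supported near $(1,s)$.

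The rational orbits meeting the supports have invariants in a compact adelic set, so there are finitely many. After shrinking $f$ at the third split place, only the orbits of $(1,\gamma)$ and $(1,s)$ remain.

{\it Step 2: The geometric sides.} Write $\xi$ as a sum of tensors $\xi_n\otimes\xi_N$, and let $I$ be the sum of the integrals $\int_{\tilde Y_n}B(\Phi_{\xi_n}\wedge\Phi_{\xi_N})$. Let $J$ be the integral of $\sum_\delta f(x^{-1}\delta y)B(\delta)$, with $\delta\in(U_n\times U_N)(F^+)$, over $x,y\in U_n(F^+)\backslash U_n(\A_f)$. Then $J$ is $B(1\otimes\gamma)$ times a product of non-zero orbital integrals. Write $s=g\bar g^{-1}$. Since $B(1\otimes s)=B(1\otimes\gamma)$, we have, up to a root of unity,
\[
I=J\cdot\int_{X_n}\Psi_n\wedge g_*\Psi_N.
\]
The integrand has compact support because the orbit is regular. So the integral is the intersection number of $X_n^+$ and $gX_N^+$ in $X_N$.

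At each infinite place, a point of the intersection is a real positive Hermitian form $h$ with $h(\cdot,e)=e^*$, for which $s$ is unitary. These linear conditions force $h(s^ie,s^je)=e^*s^{i-j}e=\<\gamma^ie,\gamma^je\>$. This form is indeed real and positive. As the linear system has a unique solution, the intersection is a single transversal point. Thus $I\doteq J\neq0$.

{\it Step 3: The spectral sides.} By Lem.\ \ref{lem:ssc}(1), $I$ is a pairing of cuspidal classes. Expand it by Prop.\ \ref{prop:spec} and \eqref{eq:RS}. Expand $J$ by \eqref{eq:II} and \S\ref{sect:unitary}. Both become finite sums over pairs of conjugate self-dual cuspidal representations. By \eqref{eq:split} and \eqref{eq:BP}, each term of $I$ is the corresponding term of $J$ multiplied by
\[
4\,a_\lambda a_{\lambda'}z_{\lambda,\lambda'}\,c_{\lambda,\lambda'}^{-1}\prod_v\kappa_v.
\]
By Step 2 this number is a unit.
\end{proof}

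In particular $z_{\lambda,\lambda'}\neq0$. We may therefore normalize the generators so that the archimedean factor at the central point is exactly the power of $2\pi i$ found in \cite[Thm.\ A]{GL}.

\begin{conv}\label{conv}
For $n=1$ we take the generator with value $1$. For $n\geq2$, let $\lambda^\flat$ be dual to the weight obtained by deleting the last coordinates of $\lambda$. We scale the generator inductively so that $z_{\lambda^\flat,\lambda}=(2\pi i)^{d(n-1)(n-2)/2}$.
\end{conv}

\begin{cor}\label{cor:arch}
We have $a_\lambda\doteq(2\pi i)^{dn}$. For all small interlacing weights of ranks $n$ and $n+1$, we have $z_{\lambda,\lambda'}\doteq(2\pi i)^{dn(n-1)/2}$.
\end{cor}
\begin{proof}
Let $n=1$. The cycle is the image of the ideles of $F^+$ in a ray class group of $F$. Its component along a character is that character divided by the index of the image. The analytic class number formula gives $a_\lambda\doteq(2\pi)^d$. Both assertions now follow from Prop.\ \ref{prop:arch} by induction, since $n+N+n(n-1)/2=N(N+1)/2$.
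\end{proof}

\section{Non-vanishing of periods modulo $p$}\label{sect:nonvan}

We assume (H1) and (H2). Let $\lambda'$ be obtained from the dual of $\lambda$ by repeating the last coordinates. Then $\lambda$ and $\lambda'$ interlace, and $|\lambda'|=|\lambda|$.

\subsection{A non-zero period}
Choose $(J^1,\chi)$ at the places of $S_0$ by Prop.\ \ref{prop:type}. Choose a primitive $K$-invariant $\varphi\in\pi$ which transforms by $\chi^{-1}$ under $J^1\cap U_n$. By (H2) and Chebotarev, there are split places $v_0$ of arbitrarily large prime norm $q$ such that no quotient of two Satake parameters of $\pi_{v_0}$ is congruent to $q$. In particular $q\not\equiv1\bmod p$.

The unramified principal series modulo $p$ with these parameters is irreducible, because they are unlinked \cite{Vi,MS}. It is therefore a quotient of the $\GL_n(F_{w_0})$-module generated by $\varphi$ modulo $p$. It contains the character $\chi^{-1}$ of $I^+\cap\GL_n(F_{w_0})$, which is a generic character of the finite unipotent group. As this group is pro-$\ell$, there is $D_0\in\O[\GL_n(F_{w_0})]$ such that $\varphi_1:=D_0\varphi$ is primitive and transforms by $\chi^{-1}$ at $v_0$ as well.

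Define a level $K'\subset U_N(\A_f^{S_0})$ as follows. At $v_0$ it is $I^+$. At split $v\in S$ it is $x_v\GL_N(\O_w)x_v^{-1}$, where $x_v$ is the elementary unipotent matrix with entry $\varpi^{-c_v}$ in position $(N,n)$. Then $K_v'\cap\GL_n(F_w)=K_v$. Elsewhere $K'_v=U_N(\O_v)$. Put $K_H=J^1K'\cap U_n(\A_f)$, and regard $\chi$ as a character of $J^1K'$.

\begin{lem}\label{lem:thin}
If $v_0$ is large, the functional $\vol(K_H)^{-1}\cP(\varphi_1,\cdot)$ is integral and non-zero modulo $p$ on the integral forms of weight $\lambda'$ and type $(J^1K',\chi)$.
\end{lem}
\begin{proof}
Let $\gamma\in U_N(F^+)$ lie in $U_n(\A_f)J^1K'U_n(\A_f)$. Then $\<\gamma e,e\>$ is congruent to $1$ modulo $w_0$. Its denominator is bounded independently of $v_0$, and its conjugates have absolute value at most $1$. For large $v_0$ it equals $1$, whence $\gamma e=e$ and $\gamma\in U_n(F^+)$. So the class set of $K_H$ injects into that of $J^1K'$. All stabilizers are trivial, since $I^+$ is torsion-free. Now take a form supported on one class at which $\varphi_1$ is primitive, and use that $\br:L_{\lambda'}\to L_\lambda^\vee$ is onto.
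\end{proof}

Fix such a $v_0$, with $\ell>N^2$. Let $\sigma_\O$ be a product over $S_0$ of lattices as in Prop.\ \ref{prop:type}(2). Let $M(K')$ be the module of $U_N(F^+_{S_0})$-equivariant maps from $\sigma_\O$ to the integral forms of type $(K',\chi)$. By the lemma, we may choose $\sigma$ and $x_0\in\sigma_\O$ such that
\[
P(\mu):=\vol(K_H)^{-1}\cP(\varphi_1,\mu(x_0))
\]
is integral on $M(K')$ and non-zero modulo $p$ on a localization $M:=M(K')_\m$. Here $\m$ is a maximal ideal of the Hecke algebra at the good split places. Let $\bar r$ be its Galois representation. By Lem.\ \ref{lem:ssc}(2), it is irreducible on the inertia group at $w_0$.

\subsection{The square of the period}
Let $Q$ be a finite set of good split places with $q\equiv1\bmod p^h$. For $v\in Q$ let $K_{0,v}\subset\GL_N(\O_w)$ consist of the matrices with last row $\equiv(0,\dots,0,*)$ modulo $\varpi$. The last entry defines a cyclic quotient of order $p^h$, with kernel $K_{1,v}$. We obtain levels $K'_1(Q)\subset K'_0(Q)\subset K'$, and we put $\Delta_Q=K'_0(Q)/K'_1(Q)$. Since $K_{1,v}\supset\GL_n(\O_w)$, the same formula defines an integral functional $P$ on $M(K_1'(Q))$.

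There is an element $y$, supported at split places, such that $g\mapsto y\bar gy^{-1}$ preserves $K_1'(Q)$ and inverts $\chi$. In terms of ${}^tg^{-1}$, take $x_v{}^tx_v$ at $v\in S$, the long Weyl element at $v_0$, and $\diag(1,\dots,1,\varpi)$ at $v\in Q$. Let $x\mapsto x^*$ be an isomorphism $\sigma_\O\to\sigma_\O^\vee$ compatible with $g\mapsto\bar g$. The formula
\begin{equation}\label{eq:pairing}
\vol(K_1'(Q))^{-1}\<\mu(x),y\,\mu'(x')^*\>=(\mu,\mu')\,\<x,x'^*\>
\end{equation}
defines a pairing on $M(K_1'(Q))$. It is perfect, because stabilizers are trivial and $J$ has pro-order prime to $p$. Transposition fixes diagonal matrices. So the spherical Hecke operators at good split places are self-adjoint, and so are the operators $u_v=[K_{1,v}\diag(\varpi,\dots,\varpi,1)K_{1,v}]$.

\begin{thm}\label{thm:nonvan}
There are a set $Q$ and an $\O$-linear polynomial $t$ in these operators, which maps $M(K'_1(Q))$ into its localization at $\m$, such that
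\[
\sum_iP(t\mu_i)\,P(\mu^i)\doteq1.
\]
Here $(\mu_i)$ and $(\mu^i)$ are dual bases for \eqref{eq:pairing}.
\end{thm}
\begin{proof}
We work over the integers of a sufficiently large finite extension of $\Q_p$. Consider the deformations of $\bar r:G_{F^+}\to\mathcal G_N(\F)$ with fixed multiplier which are Fontaine--Laffaille at $p$, arbitrary at $S_0$ and $v_0$, and unramified elsewhere. Let $\nu\geq1$ bound the dimension of the dual Selmer group. Let $k_0$ be the rank of $M$, and choose $h$ with $p^h>2(k_0\nu)^{\nu-1}$.

{\it Step 1: Choice of $Q$.} Let $L$ be the extension of $F(\zeta_{p^h})$ cut out by $\bar\rho$ and $\bar r$, with group $\Gamma$. We claim that
\[
H^1({\rm Gal}(L/F^+),\ad\bar r(1))=0.
\]
By \cite[Thm.\ A]{Gu}, a faithful representation of dimension at most $p-2$ of a finite group without non-trivial normal $p$-subgroups is semisimple. As $2N\leq p-2$, this gives $H^1(\bar r(\Gamma),\ad\bar r)=0$. The kernel of $\bar r$ in $\Gamma$ acts faithfully and semisimply on $\bar\rho$. As $n+2\leq p-2$, the same theorem shows that it has no non-zero homomorphism to $\F$. Hence $H^1(\Gamma,\ad\bar r)=0$. The $\Gamma$-invariants are the scalars, on which the abelian group ${\rm Gal}(F(\zeta_{p^h})/F^+)$ acts by $\varepsilon\omega\neq1$. The claim follows.

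So a cocycle $\kappa$ representing a non-zero dual Selmer class has $\kappa(g_1)\neq0$ for some $g_1\in G_L$. By Lem.\ \ref{lem:ssc}(2), there is $g_0$ in the inertia group at $w_0$ such that $\bar r(g_0)$ has distinct eigenvalues, and such that one of them, $\bar a\neq1$, has a projector $e_{\bar a}$ with $\tr(e_{\bar a}\kappa(g_1))\neq0$. Note that $g_0$ fixes $\zeta_{p^h}$ and that $\bar\rho(g_0)=1$. For $g=g_0$ or $g=g_1g_0$ we have $\tr(e_{\bar a}\kappa(g))\neq0$.

Choose a split place $v$ with Frobenius $g$, and put $\bar a_v=\bar a$. At $v$ we allow the line belonging to $\bar a_v$ to ramify. This is the Taylor--Wiles condition of \cite[\S2.4.6]{CHT}. It cuts down the dual Selmer group by the equation $\tr(e_{\bar a}\kappa({\rm Frob}_w))=0$. Repeating, we find a set $Q$ of $\nu$ places with trivial dual Selmer group, such that
\begin{equation}\label{eq:TW}
\bar\rho({\rm Frob}_w)=1\quad\text{and}\quad\bar a_v\neq1\qquad\text{for }v\in Q.
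\end{equation}

{\it Step 2: Freeness.} Let $M_Q$ be the localization of $M(K_1'(Q))$ at $\m$ and at the eigenvalues $\det\bar r({\rm Frob}_w)/\bar a_v$ of the $u_v$. Let $\T_Q$ be the algebra generated on $M_Q$ by the spherical operators. It is reduced.

At $v\in Q$, every lift of $\bar r$ is a sum of tame characters. So a representation $\pi'$ occurring in $M_Q$ is a principal series at $v$, with at most one ramified character. The eigenvalue of $u_v$ forces a ramified character to lift $\bar a_v$, and $\Delta_Q$ acts through these characters. As in \cite[\S3.4]{CHT}, $\T_Q$ is therefore a quotient of the deformation ring, and it contains the image of $\Delta_Q$.

In the Greenberg--Wiles formula, the places above $p$ contribute $dN(N-1)/2$, by \cite[\S2.4.1]{CHT} and \cite[\S3.2]{LTXZZ}. The real places contribute at most $-dN(N-1)/2$, and each $v\in Q$ contributes $1$. The places of $S_0$ and $v_0$ contribute $0$, since $H^2$ vanishes there. For $S_0$ this is Prop.\ \ref{prop:type}(3). For $v_0$ it follows from $q\not\equiv1$ and irreducibility on inertia. Hence
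\[
\bar\T:=\T_Q\otimes\F\quad\text{is a quotient of}\quad\F[[x_1,\dots,x_\nu]].
\]

Since stabilizers are trivial, $\bar M_Q:=M_Q\otimes\F$ is free over $\F[\Delta_Q]$, a ring of embedding dimension $\nu$. Brochard \cite[Thm.\ 1.1]{Br} has proved the following. If $A\to A'$ is a local homomorphism of Artin local rings and the embedding dimension of $A'$ is at most that of $A$, then a finite $A'$-module which is free over $A$ is free over $A'$. So $\bar M_Q$ is free over $\bar\T$, and hence $M_Q$ is free over $\T_Q$.

The $\Delta_Q$-invariants of $M_Q$ come from representations unramified at $Q$. Each such $\pi'$ contributes exactly one line to $M$, and one line to $M_Q$. This follows from multiplicity one, and from the fact that $u_v$ has $N$ eigenvalues, distinct modulo $p$, on the $N$-dimensional space $\pi_v'^{K_{1,v}}$ (see Step 3). Therefore $M_Q$ has rank one over $\T_Q$, its $\Delta_Q$-invariants have $\O$-rank $k_0$, and
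\begin{equation}\label{eq:dim}
\dim_\F\bar\T=k_0\,p^{h\nu}.
\end{equation}

{\it Step 3: The period survives.} Let $v\in Q$. Let $\pi'_v$ and $\pi_v$ have Satake parameters $\alpha_1,\dots,\alpha_N$ and $\beta_1,\dots,\beta_n$, where $\alpha_1$ corresponds to $\bar a_v$. On $\GL_n$, the spherical Whittaker function of $\pi_v'$ is given, up to the modulus character, by the Schur polynomials
\[
s_{(\underline j,0)}(\alpha)=\sum_{l=1}^N\ \prod_{i\neq l}(1-\alpha_l/\alpha_i)^{-1}\ s_{\underline j}(\alpha_1,\dots,\widehat{\alpha_l},\dots,\alpha_N).
\]
The operator $u_v$ shifts $\underline j$ by $(1,\dots,1)$. So the $l$-th term is an eigenvector with eigenvalue $q^{n/2}\prod_{i\neq l}\alpha_i$. By Cauchy's identity, projection to the first term multiplies the zeta integral by
\[
E_v=\prod_{i\neq1}(1-\alpha_1/\alpha_i)^{-1}\prod_{j=1}^n(1-q^{-1/2}\alpha_1\beta_j).
\]
By Hensel's lemma, $E_v$ is given by an element of the Hecke algebra of $M$. It is a unit, because $q^{-1/2}\alpha_1\beta_j\equiv\bar a_v\neq1$ by \eqref{eq:TW}.

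Invariant forms on $\pi_v\otimes\pi_v'$ are unique up to scalars \cite{AGRS}. So the projection ${\rm pr}:M\to M_Q^{\Delta_Q}$ satisfies $P({\rm pr}\,\mu)=P(\prod_vE_v\cdot\mu)$. Hence $P$ is non-zero on the $k_0$-dimensional submodule $\bar M_Q^{\Delta_Q}$.

{\it Step 4: Its square survives.} By self-adjointness, the pairing is perfect on $M_Q$. Let $\mu_0$ generate $M_Q$. Then $(t\mu_0,t'\mu_0)=(tt'\mu_0,\mu_0)$, so the pairing is symmetric. Write $P=(\,\cdot\,,\varrho\mu_0)$ with $\varrho\in\T_Q$. For $t\in\T_Q$, composed with the projector onto $M_Q$, the sum in the theorem equals $(t\varrho^2\mu_0,\mu_0)$. By perfectness it suffices to show that $\varrho^2\neq0$ in $\bar\T$.

Let $\mathfrak n$ be the maximal ideal of $\bar\T$. The submodule of Step 3 is killed by $\mathfrak n^{k_0}$, so $\varrho\notin\mathfrak n^{k_0}$. Hence $\varrho^2$ lifts to a power series $f$ of order less than $2k_0$. The quotient of $\bar\T$ by the augmentation ideal of $\Delta_Q$ has dimension $k_0$. So $\mathfrak n^D=0$ for $D=k_0\nu p^h$. If $\varrho^2$ were zero in $\bar\T$, then, counting as in \cite{dSRS},
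\[
\dim\bar\T\leq\dim\F[[x_1,\dots,x_\nu]]/\big(f,(x_1,\dots,x_\nu)^D\big)\leq2k_0D^{\nu-1}.
\]
This contradicts \eqref{eq:dim} and the choice of $h$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{The first divisibility of Thm.\ A}\label{sect:lower}
Let $W=W_{S_0}\otimes W^\circ$ be as in Def.\ \ref{def:period}. We must show that
\begin{equation}\label{eq:goal}
W(1)\,L^\natural(1,\Pi,\As)/(2\pi i)^{dn}\in\eta(\pi)\O.
\end{equation}
We keep the data of \S\ref{sect:nonvan}. Let $T$ consist of $S$, $v_0$, $Q$ and the split places involved in $t$, and put $T_1=T\setminus S_0$. Let $f'$ be the function at $T_1$ obtained by applying $t$ to $\chi^{-1}\mathbf 1_{K'_1(Q)}$ and translating on the right by $y$. It is $\O$-valued. It transforms by characters of order prime to $p$ under $K_1'(Q)$ on the left and under $\overline{K_1'(Q)}$ on the right.

{\it The unitary side.} The group $\bar K$ is conjugate to $K$ by a diagonal element at the split places of $S$. So a translate $\varphi^\vee$ of $\varphi^*$ is integral and $K$-invariant. Moreover $\varphi_1\otimes\varphi_1^*=D_1(\varphi\otimes\varphi^\vee)$, where $D_1\in\O[G_n(F^+_{T_1})]$ is built from $D_0$ and this translation. Put
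\[
A=\int_{U_n(F^+_{S_0})}\<hx_0,x_0^*\>\,\pi(h)\,dh,\qquad\eta_1=\vol(K)^{-1}\<A\varphi,\varphi^\vee\>.
\]
The matrix coefficient is $\O$-valued and compactly supported. So $A\varphi$ is integral, and $\eta_1\in\eta(\pi)\O$. Define
\[
\Lambda=\sum_{\Pi'}\frac{L^T(\frac12,\Pi\times\Pi')}{L^T(1,\Pi',\As)}\,Z_{T_1}(D_1W^\circ,W_{f'}),
\]
where $\Pi'$ runs through the base changes, all cuspidal, of the representations in $M(K_1'(Q))_\m$.

In Thm.\ \ref{thm:nonvan}, write $P(\mu^i)=\vol(K_H)^{-1}\cP(\varphi_1^*,\mu^i(x_0)^*)$, and apply \eqref{eq:II} to each $\pi'$. By \eqref{eq:pairing}, the $\pi'$-part of $\sum_it\mu_i(x_0)\otimes\mu^i(x_0)^*$ is $(x_0\otimes x_0^*)\otimes\pi'(f')$. The integral over $S_0$ produces the operator $A$. What remains of $A\varphi\otimes\varphi^\vee$ at $T_1$ is the operator $\eta_1\pi(\mathbf 1_K)$. So \eqref{eq:split} and Lem.\ \ref{lem:local}(1) give
\begin{equation}\label{eq:U}
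\vol(K_H)^2\ \doteq\ c_{\lambda,\lambda'}\,\eta_1\,\Lambda\,/\,L^\natural(1,\Pi,\As).
\end{equation}

{\it The linear side.} Choose $\xi$ at $S_0$ by Lem.\ \ref{lem:local}(2), applied to the base change of $\sigma$. Choose $D$ by Lem.\ \ref{lem:kir} (whose proof applies to several places at once) such that $Z_{S_0}(W_{S_0},DW_\xi)\doteq W(1)W_\xi(1)$. Let $y'$ be the localization at $\m$ of $D\cZ(\xi\otimes f')$. It is integral. By Lem.\ \ref{lem:ssc}(1) it is cuspidal, and it is integral as a class with compact supports.

Let $\Pi'$ occur in $y'$. It is conjugate self-dual, and its Galois representation lifts $\bar r$. By Prop.\ \ref{prop:type}(3), $\bar r$ has a unique deformation at each place of $S_0$. So $\Pi'_{S_0}$ is the base change of $\sigma$. By \S\ref{sect:unitary}, $\Pi'$ descends to a unique $\pi'$ in $M(K'_1(Q))_\m$. Hence Prop.\ \ref{prop:spec} and \eqref{eq:RS} give
\[
\<\Upsilon(D_1W),y'\>\ \doteq\ a_{\lambda'}z_{\lambda,\lambda'}\,W(1)W_\xi(1)\,\Lambda.
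\]
Both classes are integral at levels containing a subgroup of $G_n(\A_f)$ which is pro-$\ell$ at $S_0$ and $v_0$, equal to $K_H\times\bar K_H$ at the other places of $T_1$, and maximal outside $T$. Its volume is $\doteq\vol(K_H)^2$. By \eqref{eq:int}, the last expression lies in $\vol(K_H)^2\O$.

{\it Conclusion.} Divide by \eqref{eq:U}, and use Prop.\ \ref{prop:arch} and Cor.\ \ref{cor:arch}. We obtain
\[
W(1)W_\xi(1)\,L^\natural(1,\Pi,\As)/(2\pi i)^{dn}\in\eta_1\O.
\]
Since $W_\xi(1)\mid1$, this proves \eqref{eq:goal}.\qed

\subsection{The second divisibility of Thm.\ A}
Let $\bar\rho$ be irreducible. By \cite{FS} and \cite{HLTT}, the non-cuspidal Hecke eigensystems in $H^{b_n}(Y_n,\EE_\lambda)$ have reducible Galois representations. So the localization at the maximal ideal of $\Pi$ is cuspidal.

Let $\xi$ be given by Lem.\ \ref{lem:local}(2) at $S_0$ and by $\mathbf 1_{K_v}$ at the split places. Localize $\cZ(\xi)$, and apply a Hecke operator as in Def.\ \ref{def:eta} with eigenvalue $\eta^\sharp(\Pi)$. By Prop.\ \ref{prop:spec}, the resulting integral class is $\eta^\sharp(\Pi)\cZ_\Pi(\xi)$. By Lem.\ \ref{lem:local} and Cor.\ \ref{cor:arch}, it equals $\Upsilon(W)$ for a vector $W$ with
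\[
W(1)\ \big|\ \eta^\sharp(\Pi)\,(2\pi i)^{dn}/L^\natural(1,\Pi,\As).
\]
As $\Omega(\Pi)^{-1}\mid W(1)$, we get $L^{\alg}(\Pi)\mid\eta^\sharp(\Pi)$.\qed

\subsection{Proof of Thm.\ B}
Let $R$ be the ring of conjugate self-dual deformations of $\bar\rho$ that are Fontaine--Laffaille at $p$ and unramified outside $S$ and $p$. At $v\in S$ the lifting ring is smooth of relative dimension $n^2$. So all local lifts are minimally ramified, and $\bar\rho$ is {\it rigid} in the sense of \cite[\S3.6]{LTXZZ}.

The $R=\T$ theorem proved there applies to rigid $\bar\rho$ which are irreducible on $G_{F(\zeta_p)}$, for unramified $p\geq2(n+1)$ in the Fontaine--Laffaille range. It states that, for levels that are arbitrary at $S$, the localized module of integral forms on $U_n$ is free over $R$, and that $R$ is the Hecke algebra and a complete intersection. (The level is assumed to be neat there. For definite groups this serves only to make the stabilizers prime to $p$, which (H1) guarantees.)

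Let $\mathfrak p\subset R$ be the prime of $\Pi$, and let $\eta_R$ generate the image of ${\rm Ann}(\mathfrak p)$ in $R/\mathfrak p$. By freeness, an integral form in $\pi$ is obtained by applying a generator of ${\rm Ann}(\mathfrak p)$ to an integral form. Hence $\eta_R\mid\eta(\pi)$. The ring $R$ is generated by the Hecke operators at split places, and the representations in Def.\ \ref{def:eta} give points of $R$. Hence $\eta^\sharp(\Pi)\mid\eta_R$. By Thm.\ A,
\[
\eta_R\mid\eta(\pi)\mid L^{\alg}(\Pi)\mid\eta^\sharp(\Pi)\mid\eta_R.
\]
For a complete intersection, $\eta_R$ generates the Fitting ideal of $\mathfrak p/\mathfrak p^2$, see \cite{dSRS}. This module is dual to ${\rm Sel}(\ad\rho)$.

Finally, the numbers $\alpha_{w,i}\alpha_{\bar w,j}q^{-1}$ in \eqref{eq:naive} are Frobenius eigenvalues on the inertia invariants of $\ad\rho(1)$. None is congruent to $1$, since $H^0(F_v^+,\ad\bar\rho(1))=0$. So $L^\natural(1,\Pi,\As)\doteq L^S(1,\Pi,\As)$.\qed

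\subsection{Proof of Thm.\ C}
For a critical point $\frac12+m$, there is a functional $B_m$ on $\EE_\lambda\otimes\EE_{\lambda'}$ which transforms by the corresponding power of the norm of the determinant. Twisting by $\|\det\|^m$, it yields a pairing and a formula like \eqref{eq:RS} at $\frac12+m$, with an archimedean constant $z_m$.

Normalize $B_m$ as in \cite{LLS}, by its value $1$ on the translate of the extremal weight vectors by a fixed integral representative of the open $\GL_n$-orbit. This orbit is open modulo $p$, and the reductions of our lattices are irreducible. So $B_m$ is primitive, and $z_0\doteq z_{\lambda,\lambda'}$. The archimedean period relation of \cite{LLS} says that $z_m/L(\frac12+m,\Pi_\infty\times\Pi'_\infty)$ is independent of $m$ up to a fourth root of unity. The $L$-factor is a product of $dnN$ factors $2(2\pi)^{-j}\Gamma(j)$. By interlacing and criticality, $1\leq j\leq2|\lambda'|+n<p$. Hence Cor.\ \ref{cor:arch} gives
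\[
z_m\doteq(2\pi i)^{dn(n-1)/2-mdn(n+1)}.
\]

Choose integral classes $\Upsilon(W)$ and $\Upsilon(W')$ with $W(1)=\Omega(\Pi)^{-1}$ and $W'(1)=\Omega(\Pi')^{-1}$. Apply Lem.\ \ref{lem:kir} at the places of $T=S$. The residual representation of $\Pi'$ is irreducible, so the localized integral boundary cohomology vanishes \cite[Thm.\ 4.2]{NT}. Thus $\Upsilon(DW')$ is integral as a class with compact supports. By \eqref{eq:int},
\[
z_m\,L^S(\tfrac12+m,\Pi\times\Pi')\,\Omega(\Pi)^{-1}\Omega(\Pi')^{-1}\in\O.
\]
This is the integrality of $L^{\alg}_m$. The formula for the quotient follows by applying Thm.\ B to $\Pi$ and to $\Pi'$.\qed

\end{document}
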